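\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Brezis--Nirenberg theorem for Pucci's operators]{A priori bounds and a Brezis--Nirenberg theorem for Pucci's operators at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be one of Pucci's extremal operators, $\tilde n>2$ its effective dimension and $p$ its critical exponent in the sense of Felmer and Quaas. We prove that, if $\tilde n\ge4$, the Dirichlet problem for $\M(D^2u)+u^p+au=0$ has a positive solution in every bounded $C^2$ domain and for every $a$ between $0$ and the principal eigenvalue. This fails in balls if $\tilde n<4$. The result comes from an explicit necessary and sufficient condition on a lower order term $g(u)$ for interior a priori bounds. We also show that unbounded sequences of solutions concentrate at finitely many interior points, and that the critical Dirichlet problem in a halfspace has no positive solution, whatever its growth. The energy, the Pohozaev identity and the Kelvin transform are not available here. They are replaced by a gradient comparison with radial solutions and by reflections along the normals to the boundary.
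\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with positive solutions of the problem
\begin{equation}\label{D}
\M(D^2u)+u^p+g(u)=0\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^n$, $n\ge3$, is a bounded domain of class $C^2$, the exponent $p$ is critical and $g$ is of lower order. The principal part is one of the extremal operators
$$
\M^+_{\lambda,\Lambda}(X)=\Lambda\,{\rm tr}X^+-\lambda\,{\rm tr}X^-,\qquad
\M^-_{\lambda,\Lambda}(X)=\lambda\,{\rm tr}X^+-\Lambda\,{\rm tr}X^-,
$$
with $\Lambda\ge\lambda>0$. Solutions are meant in the viscosity sense; they are of class $C^2$ in the interior (see \cite{CC}). The effective dimension is $\tilde n=\frac\lambda\Lambda(n-1)+1$ for $\M^+_{\lambda,\Lambda}$ and $\tilde n=\frac\Lambda\lambda(n-1)+1$ for $\M^-_{\lambda,\Lambda}$. We always assume $\tilde n>2$.

Felmer and Quaas \cite{FQ} proved that there is exactly one exponent $p>\frac{\tilde n}{\tilde n-2}$ for which $\M(D^2U)+U^p=0$ has a positive radial solution in $\R^n$ such that $r^{\tilde n-2}U(r)$ has a finite positive limit as $r\to\infty$. They also proved that the Dirichlet problem for $\M(D^2u)+u^s=0$ in a ball has a positive radial solution for $1<s<p$ and none for $s\ge p$. \emph{Throughout the paper $p$ is this exponent.} It equals $\frac{n+2}{n-2}$ if $\Lambda=\lambda$, and no formula for it is known otherwise. We set
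$$
\gamma=\tilde n-2,\qquad \alpha=\frac2{p-1},\qquad \sigma=\gamma-\alpha>0,
$$
and we denote by
$$
\lambda_1=\sup\{a:\ \M(D^2\varphi)+a\varphi\le0\hbox{ in }\Omega\hbox{ for some }\varphi>0\}\in(0,\infty)
$$
the principal eigenvalue. The model case of our main result is the following.

\begin{theorem}\label{BN}
Let $g(u)=au$. If $\tilde n\ge4$, then, for every bounded $C^2$ domain and every $a\in(0,\lambda_1)$, problem \eqref{D} has a positive solution, and the set of its positive solutions is bounded in $L^\infty(\Omega)$. If $\tilde n<4$ and $\Omega$ is a ball, there is no positive solution for small $a>0$.
\end{theorem}

For $\Lambda=\lambda$ the existence and nonexistence statements are due to Brezis and Nirenberg \cite{BN}. By the definition of $\lambda_1$ there is no positive solution for $a>\lambda_1$. Note that the threshold is set by $\tilde n$ and not by $n$: in $\R^3$, the operator $\M^-_{\lambda,\Lambda}$ falls in the first case as soon as $\Lambda/\lambda\ge3/2$.

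To state the general result, fix $q\in(1,p)$ and $K>0$. Let $\G$ be the class of continuous functions $g:[0,\infty)\to[0,\infty)$ such that
$$
g(t)/t\ \hbox{ is nondecreasing},\qquad g(t)/t^q\ \hbox{ is nonincreasing},\qquad g(1)\le K .
$$
For $g\in\G$ and $m\ge1$ define
$$
\I_g(m)=m^{\sigma}\int_0^1 g\big(m^\alpha(1+ms)^{-\gamma}\big)\,s\,ds .
$$

\begin{theorem}\label{main}
Let $g\in\G$.
\begin{itemize}
\item[(i)] If $\I_g(m)\to\infty$ as $m\to\infty$, then in every bounded $C^2$ domain the positive solutions of \eqref{D} are bounded in $L^\infty(\Omega)$, and at least one exists if $g'(0)<\lambda_1$.
\item[(ii)] If $\I_g$ is bounded, then \eqref{D} has no positive solution in sufficiently small balls.
\end{itemize}
\end{theorem}

For instance, $g(u)=bu^q$ with $b>0$ falls under (i) if $q>p-\gamma/\alpha$, and under (ii) otherwise. For the Laplacian in $\R^3$ this is the condition $q>3$ of \cite{BN}. Without any assumption on $\I_g$, compactness can be lost only in the following way.

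\begin{theorem}\label{conc}
There is $\delta>0$ such that, for every $g\in\G$, every positive solution of \eqref{D} has positive derivative along the inner normals up to distance $\delta$ from $\partial\Omega$. If $u_k$ are positive solutions corresponding to $g_k\in\G$ and $\max u_k\to\infty$, then a subsequence tends to zero locally uniformly in $\overline\Omega\setminus S$, where $S$ is a finite subset of $\Omega$.
\end{theorem}

The same arguments give a Liouville theorem in $\R^n_+=\{x_n>0\}$ with no restriction on the growth.

\begin{theorem}\label{half}
If $u\in C(\overline{\R^n_+})$ is nonnegative, solves $\M(D^2u)+u^p=0$ in $\R^n_+$ and vanishes on $\partial\R^n_+$, then $u\equiv0$.
\end{theorem}

Let us describe the background. Since \eqref{D} is not variational for $\Lambda>\lambda$, existence is sought through a priori bounds and degree theory. The blow--up method of Gidas and Spruck \cite{GS} derives such bounds from Liouville theorems in the whole space and in a halfspace. For supersolutions these were proved by Cutr\`i and Leoni \cite{CL} and by Leoni \cite{L}, whose halfspace theorem was our starting point; see also \cite{AS}. Quaas and Sirakov \cite{QS} solved the Dirichlet problem for $\M(D^2u)+u^s=0$ in general domains for $1<s\le\frac{\tilde n}{\tilde n-2}$. Larger exponents were treated in balls \cite{FQ}, in domains close to balls \cite{EFQ} and in annuli \cite{GLP}, and the concentration of radial solutions as $s\uparrow p$ was described in \cite{BGLP}. The role of $p$ for nonradial solutions is raised as a question in \cite{AS,MNP}. We know of no earlier existence theorem or a priori bound at the exponent $p$ in general domains when $\Lambda>\lambda$.

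At this exponent the blow--up method cannot conclude by a Liouville theorem, because the entire solution $U$ exists. For the Laplacian one continues with the Pohozaev identity and Schoen's Harnack inequality in the interior \cite{Sc,LZ}, and with the Kelvin transform near the boundary \cite{FLN}. Harnack inequalities of this type are also known for conformally invariant fully nonlinear equations \cite{LL} and for the critical equation of the $p$--Laplacian \cite{Z}. Pucci's operators have neither conformal invariance nor divergence structure.

We proceed instead as follows. To each point $x$ we attach a number $\mu(x)$, which measures the height of the tallest radial solution taking the value $u(x)$ with slope $|\nabla u(x)|$. The function $\mu$ obeys a maximum principle, which rests on a rigidity lemma proved in Section 2. In Section 3 this yields a Harnack inequality, the discreteness of blow--up sets, and the fact that blow--up requires tall radial solutions which stay positive on a fixed ball. In Section 4 we reflect $u$ along all the normals to $\partial\Omega$ at once, and we use discreteness to show that this can be done up to a uniform distance.

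Several ingredients have a history. Gradient comparison with radial models goes back to Kr\"oger \cite{Kr} and Bakry and Qian \cite{BQ}; for semilinear equations see \cite{ABBM,EGM}. Its two--point form is used in \cite{AX}, and our first barrier is of Ishii--Lions type \cite{IL}. The use of Bony's theorem \cite{Bo} on a nonlinear degenerate inequality follows Brendle and Schoen \cite{BS}. For the Laplacian, estimates such as those in Lemma \ref{ode} are in \cite{AP}.

\section{Radial solutions and a gradient comparison principle}

In this section we first estimate the radial solutions of large height, and then we study solutions whose gradient is dominated by that of a radial one.

After a dilation of the space variable we may replace $\M$ by
$$
F(X)=\sum_{i=1}^nP(e_i),\qquad P(t)=\kappa t^+-t^-,
$$
where the $e_i$ are the eigenvalues of $X$, and $\kappa=\Lambda/\lambda$ for $\M^+_{\lambda,\Lambda}$, $\kappa=\lambda/\Lambda$ for $\M^-_{\lambda,\Lambda}$. The ellipticity constants of $F$ are $\kappa_0=\min\{1,\kappa\}$ and $\kappa_1=\max\{1,\kappa\}$. Moreover $\gamma+1=(n-1)/\kappa$, so $|x|^{-\gamma}$ solves $F(D^2w)=0$ for $x\neq0$.

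Every $g\in\G$ is locally Lipschitz, with $g\le tg'\le qg$ and $g(t)\le g(1)(t+t^q)$. We put $f(t)=t^p+g(t)$ for $t\ge0$ and $f(t)=0$ for $t<0$, and we consider
\begin{equation}\label{E}
F(D^2u)+f(u)=0 .
\end{equation}
A solution, as well as the difference of two solutions, satisfies a linear uniformly elliptic equation with locally bounded coefficients. We use freely the maximum principles, Hopf's lemma, the Krylov--Safonov Harnack inequality and the interior estimates of \cite{CC}, and the $C^1$ regularity up to the boundary \cite{SS}. In this section, positive constants $c,C$ depend only on $n,\kappa,q,K$ unless otherwise stated.

For $m>0$ let $V_m$ be the radial solution of \eqref{E} with $V_m(0)=m^\alpha$:
\begin{equation}\label{rad}
P(V'')+\frac{n-1}rV'+f(V)=0,\qquad V'(0)=0 .
\end{equation}
It is defined for all $r\ge0$, and $V_m'<0$ for $r>0$. From \eqref{rad} we get $V''+\frac{\gamma+1}rV'\le-f(V)/\kappa_1$. Hence $V_m$ either vanishes somewhere or tends to zero, and
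\begin{equation}\label{mon}
r^{\gamma+1}V'\quad\hbox{and}\quad rV'+\gamma V\quad\hbox{are nonincreasing.}
\end{equation}
For $g=0$ we have $V_m=U_m$, where $U_m(r)=m^\alpha U(mr)$, $U(0)=1$ and $r^\gamma U(r)\to A>0$. Since $\gamma(p-1)>2$, \eqref{mon} and \eqref{rad} show that the relation $U\sim Ar^{-\gamma}$ may be differentiated twice.

\begin{lemma}\label{bubble}
$U''\ne0$ almost everywhere, and there is $r_1>0$ such that $Z=rU'+\alpha U$ is positive on $(0,r_1)$ and negative on $(r_1,\infty)$.
\end{lemma}

\begin{proof}
On the set $\{U''=0\}$ we have $(n-1)U'/r+U^p=0$. Differentiating at almost every point of this set gives $pr^2U^{p-1}=n-1$, hence $rU'/U=-1/p$. A second differentiation gives $rU'/U=-\alpha$. Since $\alpha\ne1/p$, the set is null.

The function $w(t)=e^{\alpha t}U(e^t)$ solves an autonomous second order equation with locally Lipschitz right hand side. It tends to $0$ as $t\to\pm\infty$, and $\dot w=r^\alpha Z$. By uniqueness, its critical points are nondegenerate and its orbit in the plane $(w,\dot w)$ does not cross itself. Suppose that the first maximum is followed by a local minimum, with value $w_0>0$. Then each later increasing arc lies below the previous increasing arc, and each later decreasing arc lies above the previous decreasing arc. So $w\ge w_0$ from then on, which is impossible.
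\end{proof}

We set $J_m(r)=\int_0^rs\,g(U_m(s))\,ds$. Since $g(U_m(s))$ is nonincreasing in $s$, and $U$ is comparable to $(1+r)^{-\gamma}$,
\begin{equation}\label{J}
J_m(tr)\le t^2J_m(r)\ \hbox{ for }t\ge1,\qquad c\,\I_g(m)\le m^\sigma J_m(1)\le C\,\I_g(m).
\end{equation}

\begin{lemma}\label{ode}
There are $\theta\in(0,1)$ and $m_0$ such that, for $g\in\G$ and $m\ge m_0$, the following hold.
\begin{itemize}
\item[(a)] $V_m\le2U_m$ and $|V_m-U_m|\le CJ_m$ on $[0,\theta]$, and $|V_m'(r)|\ge c\,m^{-\sigma}r^{-\gamma-1}$ for $r\ge1/m$.
\item[(b)] If $r\le\theta$ and $V_m(r)>0$, then $m^\sigma r^\gamma J_m(r)\le C$.
\end{itemize}
Moreover, let $g=g_k\in\G$, $m_k\to\infty$ and $\tilde m_k/m_k\to1$.
\begin{itemize}
\item[(c)] $m_k^{-\alpha}V_{m_k}(r/m_k)\to U(r)$ in $C^1_{\rm loc}[0,\infty)$.
\item[(d)] If $\ell_k\to0$, $m_k\ell_k\to\infty$ and $V_{m_k}(\ell_k)>0$, then along a subsequence
$$
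W_k(r)=A^{-1}m_k^\sigma\ell_k^\gamma V_{m_k}(\ell_kr),\qquad \tilde W_k(r)=A^{-1}m_k^\sigma\ell_k^\gamma V_{\tilde m_k}(\ell_kr)
$$
converge in $C^1_{\rm loc}(0,\infty)$ to one and the same function $r^{-\gamma}-\tau$, $\tau\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
The case $g\equiv0$ is immediate, so we assume $g>0$ on $(0,\infty)$. The function $V(r)=m^{-\alpha}V_m(r/m)$ solves \eqref{rad} with $g$ replaced by $G(t)=m^{-\alpha p}g(m^\alpha t)$. Put $J(r)=\int_0^rsG(U(s))\,ds=m^{-\alpha}J_m(r/m)$ and $\beta=\alpha(p-q)\in(0,2)$. Then $G(t)\le K(m^{-2}t+m^{-\beta}t^q)$, and $U\le Cr^{-\alpha}$ gives
\begin{equation}\label{G}
G'(t)\le q\,G(t)/t\le Cm^{-\beta}r^{\beta-2}\qquad\hbox{for }0<t\le2U(r),\ r\le m .
\end{equation}

\emph{Step 1: stability.} Let $(\tilde V,\tilde G)$ be either $(U,0)$ or the rescaled pair corresponding to some $\tilde m\in[m/2,2m]$. Suppose $V,\tilde V\le2U$ on $[0,r]$, with $r\le m$. The difference $h=V-\tilde V$ satisfies $h(0)=h'(0)=0$ and
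$$
a(s)h''+\frac{n-1}sh'=-E,\qquad E=b(s)h+(G-\tilde G)(V),
$$
where $\kappa_0\le a\le\kappa_1$ and $0\le b\le C(U^{p-1}+m^{-\beta}s^{\beta-2})$. In particular $\int_0^rs\,b\,ds\le C$. With $\nu=(n-1)/\kappa_1>1$, an integrating factor gives $|h'(r)|\le C\int_0^r(s/r)^\nu|E|\,ds$. Hence $|h(r)|+r|h'(r)|\le C\int_0^rs|E|\,ds$, and by Gronwall's lemma
\begin{equation}\label{stab}
|h(r)|+r|h'(r)|\le C\int_0^rs\,|G-\tilde G|(V(s))\,ds .
\end{equation}
Until Step 5 we take $\tilde V=U$. Then the right hand side is at most $CJ(r)$, and on bounded intervals $|h''|\le CG(1)\le Cm^{-\beta}$. A continuity argument now gives (c). By \eqref{mon} we also get $|V'|\ge cr^{-\gamma-1}$ for $r\ge1$ and $m$ large, which is the last assertion in (a).

\emph{Step 2: a sign condition.} Let $a_0=\kappa$ where $U''>0$ and $a_0=1$ elsewhere. Let $\omega>0$ solve $\omega'/\omega=(n-1)/(a_0r)$, so that $\omega$ is a multiple of $r^{n-1}$ near $0$ and of $r^{\gamma+1}$ near infinity. Put
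$$
\mathcal L\varphi=a_0\varphi''+\frac{n-1}r\varphi'+pU^{p-1}\varphi,\qquad \zeta=-\omega Z/a_0 .
$$
By scale invariance $\mathcal LZ=0$ almost everywhere. So, for $\varphi\in C^2[0,\infty)$ with $\varphi'(0)=0$,
\begin{equation}\label{Wr}
\omega\,(\varphi'Z-\varphi Z')(r)=-\int_0^r\zeta\,\mathcal L\varphi\,ds .
\end{equation}
Since $\mathcal LU=(p-1)U^p$, the choice $\varphi=U$ gives $\int_0^\infty\zeta U^p\,ds=0$. Note that $Z\sim-\sigma Ar^{-\gamma}$ at infinity, so $|\zeta|\le Cs$ everywhere and $\zeta\ge cs$ for $s\ge2r_1$.

Let $H=G(U(r_1))/U(r_1)^p$. Since $G(t)/t^q$ is nonincreasing and $q<p$, the function $\zeta\,(G(U)-HU^p)$ is nonnegative, and it is at least $c\,sG(U)$ for $s\ge2r_1$. Also $J(2r_1)\le CH\le C(J(3r_1)-J(2r_1))$. Since $\int_0^r\zeta U^p\to0$, there is a fixed $r_0$ such that
\begin{equation}\label{sign}
\int_0^r\zeta\,G(U)\,ds\ge cJ(r)\qquad\hbox{for }r\ge r_0 .
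\end{equation}

\emph{Step 3: the deviation from $U$.} For $\eta\in(0,1/2)$ let $r_\eta$ be the largest $r\le\theta m$ such that $|h|\le\eta U$ on $[0,r]$. By (c), $r_\eta\to\infty$ as $m\to\infty$, uniformly in $g$. On $[1,r_\eta]$ we have $|V'|/r\ge cr^{-\gamma-2}$, while $V^p+G(V)\le Cr^{-\gamma p}+C\theta^\beta r^{-\gamma-2}$ by \eqref{G}. We fix $\theta$ small and enlarge $r_0$, so that $U''>0$ and $V''>0$ on $[r_0,r_\eta]$. Write $\mathcal Lh=-G(U)+\mathcal E$, where
$$
\mathcal E=(a_0-a)h''+\big[U^p+pU^{p-1}h-V^p\big]+\big[G(U)-G(V)\big].
$$
The first term vanishes outside $[0,r_0]\cap\{|U''|\le|h''|\}$. By Lemma \ref{bubble} the measure of this set tends to zero as $m\to\infty$, and on it $|h''|\le CG(1)\le CJ(r_0)$. The other two terms are bounded by $C\eta U^{p-1}J$ and $C\eta G(U)$. Therefore
$$
\int_0^rs|\mathcal E|\,ds\le(C\eta+o(1))J(r)\qquad\hbox{for }r_0\le r\le r_\eta .
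$$
Fix $\eta$ small and $m_0$ large. Then \eqref{Wr} and \eqref{sign} give $\omega(h'Z-hZ')\ge cJ$ on $[r_0,r_\eta]$. As $r\to\infty$, $\omega Z/r$ has a negative limit and $rZ'/Z\to-\gamma$. Since $|h|\le CJ$, there is a fixed $r_2$ such that
\begin{equation}\label{dev}
rh'+\gamma h\le-cJ(r)\qquad\hbox{for }r_2\le r\le r_\eta .
\end{equation}

\emph{Step 4: proof of {\rm (a)} and {\rm (b)}.} Multiply \eqref{dev} by $r^{\gamma-1}$ and integrate over $[r_\eta/2,r_\eta]$. Since $r^\gamma|h|\le C$, \eqref{J} gives $r_\eta^\gamma J(r_\eta)\le C$. If $r_\eta=\theta m$, then (a) and (b) follow.

Otherwise $|h(r_\eta)|=\eta U(r_\eta)$, so $J(r_\eta)\ge cr_\eta^{-\gamma}$. We have $rU'+\gamma U=o(r^{-\gamma})$. Hence \eqref{dev} and \eqref{mon} give $rV'+\gamma V\le-cr_\eta^{-\gamma}$ for all $r\ge r_\eta$, if $m_0$ is large. Thus $r^\gamma V$ decreases for $r\ge r_\eta$ and vanishes before $Cr_\eta$. The first fact gives $V\le2U$ everywhere, and then (a) follows from \eqref{stab}. The second fact and \eqref{J} give (b).

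\emph{Step 5: proof of {\rm (d)}.} Let $L_k=m_k\ell_k$. By (b) and \eqref{J}, $L_k^\gamma J(L_kr)\le C\max\{1,r^2\}$. By \eqref{stab}, $W_k$ is then bounded in $C^1_{\rm loc}(0,\infty)$, and $|W_k-A^{-1}L_k^\gamma U(L_kr)|\le C$ for $r\le1$. Since $f(t)\le Ct(1+t^{p-1})$, for $t>0$ we have
\begin{equation}\label{small}
\ell_k^2f(t)/t\le C\big(\ell_k^2+L_k^{2-\gamma(p-1)}r^{-\gamma(p-1)}\big)\to0\qquad\hbox{if }t\le2U_{m_k}(\ell_kr).
\end{equation}
So a subsequence of $W_k$ converges in $C^1_{\rm loc}$ to a nonincreasing solution of $P(W'')+(n-1)W'/r=0$ such that $W-r^{-\gamma}$ is bounded near $0$. This forces $W=r^{-\gamma}-\tau$. Finally, $\tilde m_k/m_k\to1$ implies $|G-\tilde G|\le o(1)G$, and \eqref{stab} shows that $\tilde W_k$ has the same limit.
\end{proof}

We turn to nonradial solutions. Let $V$ be a radial solution of \eqref{E} with $V'<0$, and let $u=V(\rho)$ be a solution of the same equation, with $\rho>0$. Dividing the equation by $|V'(\rho)|$, and setting $\chi=V''/|V'|$, we find
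\begin{equation}\label{rho}
F\big(\chi(\rho)\,\nabla\rho\otimes\nabla\rho-D^2\rho\big)=P(\chi(\rho))-\frac{n-1}\rho .
\end{equation}
The same holds for $f=0$ and $V=r^{-\gamma}$. In the next two lemmas $\chi$ is any continuous function, and $\rho$ is a positive $C^2$ solution of \eqref{rho} in an open set $D$ with $|\nabla\rho|\le1$. For $x\ne y$ we write $d=|x-y|$ and $e=(y-x)/d$, and we denote by $\pi$ the orthogonal projection onto $e^\perp$.

\begin{lemma}\label{two}
For every closed ball $\overline B\subset D$ there is $C_0$ with the following property. Let $x\ne y$ belong to $\overline B$, let $\delta>0$ and $0<\eps\le1$, and assume that
\begin{gather*}
|\nabla\rho(x)-e|+|\nabla\rho(y)-e|+|\rho(y)-\rho(x)-\delta|\le\eps,\\
\langle D^2\rho(y)\zeta,\zeta\rangle-\langle D^2\rho(x)\xi,\xi\rangle\le\delta^{-1}|\pi(\zeta-\xi)|^2+\eps(|\xi|^2+|\zeta|^2)\quad\hbox{for all }\xi,\zeta\in\R^n .
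\end{gather*}
Then $\rho_{ee}(x)-\rho_{ee}(y)\le C_0\eps$.
\end{lemma}

\begin{proof}
Here constants may depend on $\overline B$, $\rho$ and $\chi$. Let $X=D^2\rho(x)+\eps I$ and $Y=D^2\rho(y)-\eps I$, so that
$$
\langle Y\zeta,\zeta\rangle-\langle X\xi,\xi\rangle\le\delta^{-1}|\pi(\zeta-\xi)|^2 .
$$
In particular $X_{ee}\ge0\ge Y_{ee}$, and the expressions
$$
\langle X'\xi,\xi\rangle=\inf_{s\in\R}\langle X(\xi+se),\xi+se\rangle,\qquad
\langle Y'\zeta,\zeta\rangle=\sup_{s\in\R}\langle Y(\zeta+se),\zeta+se\rangle
$$
are finite. They define symmetric matrices with $X'e=Y'e=0$, $X\ge X'$ and $Y\le Y'$. Let $a_i$ and $b_i$, $1\le i\le n-1$, be their eigenvalues on $e^\perp$ in increasing order. The choice $\xi=t\zeta$ shows that
\begin{equation}\label{ric}
b_i\le t^2a_i+(1-t)^2/\delta\qquad\hbox{for every }t\in\R .
\end{equation}
Let $Q(s)=-P(-s)=s^+-\kappa s^-$ and $t=\rho(x)/(\rho(x)+\delta)\in(0,1)$. We claim that
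$$
Q(b_i)\le t^2Q(a_i)+(1-t)^2/\delta .
$$
If $a_i\ge0$, this follows from \eqref{ric}. If $a_i<0$, we use \eqref{ric} with $1$ in place of $t$ and get $Q(b_i)\le Q(a_i)\le t^2Q(a_i)$.

Now ${\rm tr}(X-X')\ge X_{ee}$ and ${\rm tr}(Y'-Y)\ge-Y_{ee}$. By \eqref{rho} and uniform ellipticity,
\begin{align*}
P(\chi(\rho(x)))-\frac{n-1}{\rho(x)}-C\eps&\le F\big(\chi(\rho(x))\,e\otimes e-X\big)\le P(\chi(\rho(x)))-\sum_iQ(a_i)-\kappa_0X_{ee},\\
P(\chi(\rho(y)))-\frac{n-1}{\rho(y)}+C\eps&\ge F\big(\chi(\rho(y))\,e\otimes e-Y\big)\ge P(\chi(\rho(y)))-\sum_iQ(b_i)-\kappa_0Y_{ee}.
\end{align*}
We combine these with the claim and with the identity $t^2/\rho(x)+(1-t)^2/\delta=1/(\rho(x)+\delta)$. The result is
$$
\kappa_0(t^2X_{ee}-Y_{ee})\le\frac{n-1}{\rho(x)+\delta}-\frac{n-1}{\rho(y)}+C\eps\le C\eps .
$$
Since $t$ is bounded away from zero, the lemma follows.
\end{proof}

\begin{lemma}\label{ray}
If $e_0=\nabla\rho(x_0)$ is a unit vector, then $\rho(x_0+te_0)=\rho(x_0)+t$ on the largest interval containing $t=0$ on which $x_0+te_0\in D$.
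\end{lemma}

\begin{proof}
Let $B$ be a ball centered at $x_0$ with $\overline B\subset D$, and let $C_0$ be given by Lemma \ref{two}. On $\overline B\times\overline B$ we have
$$
\Theta(x,y):=\rho(y)-\rho(x)-|x-y|\le0 .
$$
Call a pair $x\ne y$ \emph{tight} if $\Theta(x,y)=0$. In that case $\nabla\rho=e$ on the segment $[x,y]$. Note that the Hessian of $|x-y|$ in the direction $(\xi,\zeta)$ is $|\pi(\zeta-\xi)|^2/d$.

\emph{Step 1: every ball $\overline B_{2r}(x_0)\subset B$ contains a tight pair.} Suppose not. For $N\ge1/r$ let
$$
\phi(x,y)=d\,\eta(y)+Nd^2,\qquad\eta(y)=1-3|y-x_0|^2/r^2,
$$
on the set where $|y-x_0|\le r$ and $d\le1/N$. We have $\phi\le0$ where $|y-x_0|=r$ or $d=0$, and $\Theta<0$ on the compact set where $d=1/N$. So $\Theta+\eps\phi\le0$ on these sets, for $\eps$ small. On the other hand $\Theta(x_0-de_0,x_0)=o(d)$, while $\phi(x_0-de_0,x_0)\ge d$. Hence $\Theta+\eps\phi$ has a positive interior maximum at some pair $x\ne y$.

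At that pair, $|\Theta|+|\nabla\Theta|\le C_1\eps$. With $\delta=d/(1-\eps\eta(y))$, the second order condition gives
$$
\langle D^2\rho(y)\zeta,\zeta\rangle-\langle D^2\rho(x)\xi,\xi\rangle\le\delta^{-1}|\pi(\zeta-\xi)|^2+C_1\eps(|\xi|^2+|\zeta|^2)-2N\eps|\zeta-\xi|^2 .
$$
Here $C_1$ depends on $r$ but not on $N$, because $Nd\le1$. Since $|\delta-d|\le C_1\eps$, Lemma \ref{two} gives $\rho_{ee}(x)-\rho_{ee}(y)\le C_2\eps$, with $C_2$ independent of $N$. The choice $\zeta=-\xi=e$ gives $\rho_{ee}(x)-\rho_{ee}(y)\ge(8N-2C_1)\eps$. This is a contradiction for $N$ large.

\emph{Step 2: tight pairs can be stretched.} The set $T$ of tight pairs is closed in $O=\{(x,y)\in B\times B:x\ne y\}$. Consider on $O$ the smooth vector fields $E_1=(e,0)$ and $E_2=(0,e)$. Let $\mathcal B\subset O$ be an open ball with center $\mathbf c$ and radius $s$, disjoint from $T$, and let $\mathbf x_0\in T\cap\partial\mathcal B$. We claim that $E_1(\mathbf x_0)$ and $E_2(\mathbf x_0)$ are orthogonal to $\mathbf x_0-\mathbf c$.

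Suppose not. Shrinking $\mathcal B$, we may assume that $\overline{\mathcal B}\cap T=\{\mathbf x_0\}$. Choose a closed ball $\mathcal N\subset O$ centered at $\mathbf x_0$ on which $\sum_j\langle\mathbf x-\mathbf c,E_j(\mathbf x)\rangle^2\ge c_1>0$. Let $\phi=\exp(-N|\mathbf x-\mathbf c|^2)-\exp(-Ns^2)$ with $N\ge1$. For $\eps$ small, $\Theta+\eps\phi$ is negative on $\partial\mathcal N$ and vanishes at $\mathbf x_0$. So it has a nonnegative interior maximum at some $\mathbf x=(x,y)$. With $\eps'=\eps\exp(-N|\mathbf x-\mathbf c|^2)$ we have there
$$
|\Theta|\le\eps',\qquad|\nabla\Theta|\le C_3N\eps',\qquad D^2\Theta\le2N\eps'I-4N^2\eps'(\mathbf x-\mathbf c)\otimes(\mathbf x-\mathbf c).
$$
Lemma \ref{two} with $\delta=d$ gives $\rho_{ee}(x)-\rho_{ee}(y)\le C_4N\eps'$, with $C_4$ independent of $N$. Testing the last inequality on $E_1$ and $E_2$ gives $\rho_{ee}(x)-\rho_{ee}(y)\ge(4c_1N^2-4N)\eps'$. This is a contradiction for $N$ large, and the claim is proved.

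By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, if a Lipschitz vector field is orthogonal to all the exterior normals of a relatively closed set, in the sense just verified, then every integral curve meeting the set is contained in it. Therefore $\rho$ is affine with slope one on the whole chord of $B$ through any tight pair.

By Step 1 there are tight pairs converging to $(x_0,x_0)$, and their directions converge to $e_0$. So $\rho(x_0+te_0)=\rho(x_0)+t$ as long as $x_0+te_0\in B$. At these points $\nabla\rho=e_0$, and the argument can be repeated from them.
\end{proof}

\section{A Harnack type inequality and interior blow--up}

In this section we use the radial solutions to measure how concentrated a solution is at each point, and we deduce the structure of blow--up sets. For $g\in\G$, $m\ge1$ and $t>0$ let
$$
\psi_m(t)=|V_m'(V_m^{-1}(t))|\ \hbox{ if }t\le m^\alpha,\qquad\psi_m(t)=m^\alpha-t\ \hbox{ if }t>m^\alpha .
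$$
This function is continuous in $(m,t)$. For $t$ in a compact subset of $(0,\infty)$ and $m$ large, Lemma \ref{ode} gives $1/m\le V_m^{-1}(t)\le C(m^\sigma t)^{-1/\gamma}$, and hence $\psi_m(t)\ge c\,m^{\sigma/\gamma}t^{1+1/\gamma}\to\infty$. For a positive solution $u$ of \eqref{E} we may therefore define
$$
\mu(x)=\max\Big(\{1\}\cup\{m\ge1:\ |\nabla u(x)|\ge\psi_m(u(x))\}\Big).
$$
The function $\mu$ is finite and upper semicontinuous, and it has the following properties.
\begin{itemize}
\item[(P1)] $\mu\ge u^{1/\alpha}$.
\item[(P2)] If $\mu(x)=m>1$, then $u(x)=V_m(r)$ and $|\nabla u(x)|=|V_m'(r)|$ for some $r\ge0$.
\item[(P3)] If $\mu\le m$ in a ball, then $|\nabla u|\le\psi_m(u)$ there. Thus $\rho_m:=V_m^{-1}(u)\ge0$ is $1$--Lipschitz in the ball, and it is a $C^2$ solution of \eqref{rho} where it is positive.
\end{itemize}

\begin{lemma}\label{maxp}
If $u$ is a positive solution of \eqref{E} near a closed ball $\overline B$, then $\max_{\overline B}\mu=\max_{\partial B}\mu$.
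\end{lemma}

\begin{proof}
Suppose that the maximum is $m>1$ and is attained at $x_0\in B$. If $\rho_m(x_0)=0$, then $u\ge V_m(|x-x_0|)$ by (P3), with equality at $x_0$. By the strong maximum principle the two solutions coincide near $x_0$, and we may move $x_0$ slightly. So we may assume $\rho_m(x_0)>0$, and then $|\nabla\rho_m(x_0)|=1$ by (P2). By Lemma \ref{ray}, $|\nabla\rho_m|=1$ along the ray from $x_0$ in the direction $\nabla\rho_m(x_0)$, up to $\partial B$. At the endpoint $\mu=m$.
\end{proof}

The next lemma says that $\rho_m$ looks like a distance function near the points where $\mu$ is almost maximal.

\begin{lemma}\label{cone}
Let $u_k$ be positive solutions of \eqref{E} in $B_{\delta_k}(x_k)$, with $g=g_k\in\G$ and $\delta_k\le1$. Assume that $\mu_k\le m_k$ in this ball, $m_k\to\infty$ and $\mu_k(x_k)/m_k\to1$. Let $\rho_k=V_{m_k}^{-1}(u_k)$, and assume that $\ell_k:=1/m_k+\rho_k(x_k)=o(\delta_k)$. Then there is $z$ with $|z|\le1$ such that, along a subsequence,
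$$
v_k(y):=\rho_k(x_k+\ell_ky)/\ell_k\to|y-z|\qquad\hbox{locally uniformly in }\R^n .
$$
\end{lemma}

\begin{proof}
Along a subsequence, $v_k$ converges to a nonnegative $1$--Lipschitz function $v$ on $\R^n$ with $v(0)\le1$. Let $\tilde m_k=\mu_k(x_k)$.

Assume first that $m_k\ell_k$ has a finite limit $L\ge1$, and let $\rho(y)=Lv(y/L)$. By Lemma \ref{ode}(c) and interior estimates, $m_k^{-\alpha}u_k(x_k+y/m_k)$ converges in $C^1_{\rm loc}$ to $u=U(\rho)$, which solves $F(D^2u)+u^p=0$. By (P2) and Lemma \ref{ode}(c) applied to $\tilde m_k$, we have $|\nabla u(0)|=|U'(\rho(0))|$. So either $\rho(0)=0$ or $|\nabla\rho(0)|=1$. In the second case we follow the line of Lemma \ref{ray} backwards. In both cases we find a point $z'$ with $\rho(z')=0$. Then $u\ge U(|y-z'|)$, with equality at $z'$, and the strong maximum principle gives $\rho=|y-z'|$.

Assume now that $m_k\ell_k\to\infty$, so that $v(0)=1$. Lemma \ref{ode}(d) applies with $\rho_k(x_k)$ in place of $\ell_k$, and the ratio of these two numbers tends to $1$. So its conclusion holds for $\ell_k$ too. The functions
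$$
w_k(y)=A^{-1}m_k^\sigma\ell_k^\gamma u_k(x_k+\ell_ky)=W_k(v_k(y))
$$
then converge to $v^{-\gamma}-\tau$ locally uniformly in $\{v>0\}$. By \eqref{small} the convergence is in $C^1_{\rm loc}$, and $F(D^2v^{-\gamma})=0$ in $\{v>0\}$. By (P2), $w_k(0)=\tilde W_k(r_k)$ and $|\nabla w_k(0)|=|\tilde W_k'(r_k)|$ for some $r_k$. Since $\tilde W_k$ is decreasing and tends to $r^{-\gamma}-\tau$, we get $r_k\to1$, and hence $|\nabla v(0)|=1$.

By Lemma \ref{ray}, $v$ vanishes at $z=-\nabla v(0)$. So $v^{-\gamma}\ge|y-z|^{-\gamma}$, with equality at $y=0$. By the strong maximum principle, $v=|y-z|$ in the component of $\{v>0\}$ containing the origin. The boundary of this component reduces to $\{z\}$, so the component is $\R^n\setminus\{z\}$.
\end{proof}

\begin{lemma}\label{grow}
There are $\eps_0,c_0\in(0,1)$ and $m_1\ge m_0$ with the following property. Let $u$ be a positive solution of \eqref{E} in $B_\delta(x_0)$, with $g\in\G$ and $\delta\le1$. Assume that $m\ge m_1$, that $\mu\le m$ in $B_\delta(x_0)$ and that $\mu(x_0)\ge(1-\eps_0)m$. Then there is $x\in B_\delta(x_0)$ such that
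$$
\mu(x)\ge\mu(x_0),\qquad 1/m+\rho_m(x)\ge c_0\delta .
$$
\end{lemma}

\begin{proof}
Otherwise we find a sequence of solutions, with $x_0=0$, such that $m_k\to\infty$, $\mu_k(0)/m_k\to1$ and $1/m_k+\rho_k=o(\delta_k)$ uniformly on the compact set
$$
T_k=\{x:\ |x|\le\delta_k/2,\ \mu_k(x)\ge\mu_k(0)\}.
$$
Let $x_k$ maximize $\rho_k(x)-|x|/2$ on $T_k$. Since $0\in T_k$, we have $|x_k|\le2\rho_k(x_k)=o(\delta_k)$. So Lemma \ref{cone} applies in $B_{\delta_k/2}(x_k)$. By Lemma \ref{maxp} there is $x_k'\in T_k$ with $|x_k'-x_k|=5\ell_k$. Lemma \ref{cone} gives $\rho_k(x_k')\ge(4-o(1))\ell_k$ along a subsequence. The choice of $x_k$ gives $\rho_k(x_k')\le\rho_k(x_k)+\frac52\ell_k\le\frac72\ell_k$, a contradiction.
\end{proof}

We can now prove an inequality of Schoen's type. By (P1) it bounds the product $u(x_0)^{\sigma/\alpha}\min u$, and $\sigma/\alpha=1$ for the Laplacian.

\begin{theorem}\label{harnack}
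Let $u$ be a positive solution of \eqref{E} near $\overline B_\delta(x_0)$, with $g\in\G$ and $\delta\le1$. If $\mu(x_0)\ge m_1$, then
$$
\mu(x_0)^\sigma\min_{\overline B_\delta(x_0)}u\le C\delta^{-\gamma},\qquad C=C(n,\kappa,q,K).
$$
\end{theorem}

\begin{proof}
Let $\bar x$ maximize $\mu(x)^{\sigma/\gamma}(\delta-|x-x_0|)$ on $\overline B_\delta(x_0)$, and let $d=\delta-|\bar x-x_0|$. Define $s\in(0,1)$ by $(1-s)^{\gamma/\sigma}=1-\eps_0$, and put $m=\mu(\bar x)/(1-\eps_0)\ge m_1$. Then $\mu\le m$ in $B_{sd}(\bar x)$. Let $x$ be the point given by Lemma \ref{grow} in this ball. By Lemma \ref{ode}(a),
$$
u(x)=V_m(\rho_m(x))\le Cm^{-\sigma}\big(1/m+\min\{\rho_m(x),\theta\}\big)^{-\gamma}\le Cm^{-\sigma}d^{-\gamma}\le C\mu(x_0)^{-\sigma}\delta^{-\gamma}.\qedhere
$$
\end{proof}

Let $u_k$ be a sequence of positive solutions of \eqref{E} in a domain $D$, with $g=g_k\in\G$. After a diagonal extraction we may assume that $\sup_Bu_k$ has a limit in $[0,\infty]$ for every ball $B$ of a countable base of $D$. Then there is a relatively closed set $S\subset D$, the \emph{blow--up set}, such that $u_k$ is locally bounded in $D\setminus S$ and every point of $S$ is the limit of points $x_k$ with $u_k(x_k)\to\infty$. This set does not change under further extractions.

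\begin{theorem}\label{interior}
The set $S$ is discrete. If $S\ne\emptyset$, then $u_k\to0$ locally uniformly in $D\setminus S$, and along a subsequence there are $m_k\to\infty$ such that $\I_{g_k}(m_k)$ is bounded.
\end{theorem}

\begin{proof}
Let $x_0\in S$ and $\overline B_{4r}(x_0)\subset D$, with $4r\le1$. In this proof constants may depend on $r$. Take $x_k\to x_0$ with $u_k(x_k)\to\infty$, and put $t_k=u_k(x_k)^{-1/(2\alpha)}$. Let $y_k$ maximize $u_k(x)^{1/\alpha}(t_k-|x-x_k|)$ on $\overline B_{t_k}(x_k)$. Then $y_k\to x_0$ and $n_k:=u_k(y_k)^{1/\alpha}\to\infty$. Moreover $n_k(t_k-|y_k-x_k|)\to\infty$, so $u_k\le2^\alpha n_k^\alpha$ in $B_{2/n_k}(y_k)$ for large $k$.

By the Krylov--Safonov inequality, $u_k\ge cn_k^\alpha$ on $\overline B_{1/n_k}(y_k)$. We compare $u_k$ with $cn_k^{-\sigma}(|x-y_k|^{-\gamma}-(3r)^{-\gamma})$ in the annulus $1/n_k<|x-y_k|<3r$, and we get $u_k\ge cn_k^{-\sigma}$ on $\overline B_{2r}(x_0)$. Theorem \ref{harnack} now gives $\mu_k\le Cn_k$ on $\overline B_r(x_0)$, while $\mu_k(y_k)\ge n_k$. Set
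$$
M_k(s)=\max_{\overline B_s(x_0)}\mu_k,\qquad0<s\le r .
$$
By Helly's theorem, along a subsequence $M_k/n_k$ converges pointwise to a nondecreasing function $M$ with values in $[1,C]$. In particular $M(s)$ has a positive limit as $s\to0$.

Choose $s\le r/2$ with $M(s)>(1-\eps_0)M(2s)$, and let $m_k=M_k(2s)$. We apply Lemma \ref{grow} in the ball of radius $s$ centered at a maximum point of $\mu_k$ in $\overline B_s(x_0)$. It gives a point where $\rho_{m_k}\ge c_0s/2$. Since $u_k$ is positive there, $V_{m_k}(r')>0$ for $r'=\min\{\theta,c_0s/2\}$. By Lemma \ref{ode}(b) and \eqref{J}, $\I_{g_k}(m_k)$ is bounded.

Next suppose that there are points $x^j\in S$ with $0<s_j:=|x^j-x_0|\to0$. Then $M(s_j)/M(\sqrt{s_j})\to1$. We choose $k=k(j)\to\infty$ so fast that, with $m_j'=M_k(\sqrt{s_j})$, the following hold as $j\to\infty$:
\begin{itemize}
\item $M_k(s_j)/m_j'\to1$ and $1/m_j'+(m_j')^{-\sigma/\gamma}=o(s_j)$;
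\item $u_k\ge1$ at some point within distance $o(s_j)$ of $x_0$, and at some point within distance $o(s_j)$ of $x^j$.
\end{itemize}
The function $\rho^j=V_{m_j'}^{-1}(u_k)$ is $1$--Lipschitz in $B_{\sqrt{s_j}}(x_0)$. By Lemma \ref{ode}(a), it is $o(s_j)$ at $x_0$ and at $x^j$. We apply Lemma \ref{grow} in the ball of radius $s_j$ centered at a maximum point of $\mu_k$ in $\overline B_{s_j}(x_0)$. It gives $z_j\in B_{2s_j}(x_0)$ such that
$$
\mu_k(z_j)/m_j'\to1,\qquad c_0s_j\le1/m_j'+\rho^j(z_j)\le3s_j .
$$
By Lemma \ref{cone} in $B_{\sqrt{s_j}/2}(z_j)$, a subsequence of $\rho^j(x_0+s_jy)/s_j$ converges to a function of the form $|y-z|$. But the limit vanishes at the origin and at a point of the unit sphere. This contradiction shows that $S$ is discrete.

Finally, choose $R\in(r,2r)$ with $\partial B_R(x_0)\cap S=\emptyset$. By Theorem \ref{harnack} at $y_k$ and the minimum principle, $\min_{\partial B_R(x_0)}u_k\to0$. The Krylov--Safonov inequality in the connected set $D\setminus S$ gives $u_k\to0$ locally uniformly there.
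\end{proof}

\section{Monotonicity near the boundary and the existence theorem}

In this section we show that blow--up stays away from the boundary, and we prove the results of the Introduction.

Let $u$ be a positive solution of \eqref{E} vanishing on the boundary of its domain. For a boundary point $\xi$ with inner unit normal $\nu(\xi)$, put $u_\xi(s)=u(\xi+s\nu(\xi))$. We say that $t>0$ is \emph{good at $\xi$} if
$$
u_\xi'(t)>0\qquad\hbox{and}\qquad u_\xi(2t-s)>u_\xi(s)\ \hbox{ for }0\le s<t .
$$
In a bounded domain we only consider $t\le\delta_0$, where normal coordinates are valid up to distance $2\delta_0$. The condition means that the averages of $u_\xi'$ over the intervals $[t-\tau t,t+\tau t]$ are positive for all $\tau\in[0,1]$. So, by Hopf's lemma, the pairs $(\xi,t)$ which are not good form a closed set that does not approach $\{t=0\}$ over compact parts of the boundary.

\begin{lemma}\label{bdry}
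Let $\Omega_k$ be either $\R^n_+$ or the image of $\Omega$ under a similarity whose ratio tends to infinity, with $0\in\partial\Omega_k$ and $\nu(0)=e_n$. Let $u_k$ be positive solutions of \eqref{E} in $\Omega_k$ vanishing on $\partial\Omega_k$, with $g=g_k\in\G$ and $g_k(1)\to0$. Assume that, for every $L>0$ and $t_0<1$, all $t\le t_0$ are good at all points of $\partial\Omega_k\cap B_L$ when $k$ is large. Then $t=1$ is good at $0$ for infinitely many $k$.
\end{lemma}

\begin{proof}
The domains $\Omega_k$ converge to $\R^n_+$, and the normals converge to $e_n$, locally uniformly. We extract a subsequence with blow--up set $S\subset\R^n_+$. It is discrete by Theorem \ref{interior}, applied on compactly contained subdomains. By assumption $u_k$ increases along the normals up to distance $1-o(1)$. So a point of $S$ with $x_n<1$ would produce a vertical segment in $S$. Hence $S\subset\{x_n\ge1\}$.

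Let $w_k=u_k/u_k(e_n/2)$. By the Krylov--Safonov inequality, $w_k$ is locally bounded above and away from zero in the connected set $\R^n_+\setminus S$. By monotonicity, $u_k$ and $w_k$ are also locally bounded up to $\partial\Omega_k$. A barrier then gives $w_k\le C_L\,{\rm dist}(x,\partial\Omega_k)$ in $B_L\cap\Omega_k\cap\{x_n<1/2\}$. Thus a subsequence converges in $C^1_{\rm loc}(\R^n_+\setminus S)$ to a positive solution $w$ of $F(D^2w)+bw^p=0$, for some $b\ge0$, which vanishes continuously on $\{x_n=0\}$.

Write $w^t(x)=w(x',2t-x_n)$. Since the assumption holds at \emph{all} boundary points, in the limit $w^t\ge w$ in $\{0<x_n<t\}$ for every $t\le1$, outside the reflection of $S$. This set is connected, and $w^t-w$ is not identically zero on it, because $w=0$ on $\{x_n=0\}$. The strong maximum principle and Hopf's lemma give
\begin{equation}\label{strict}
w^t>w\ \hbox{ for }0<x_n<t\le1,\qquad\partial_nw>0\ \hbox{ for }0<x_n\le1,
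\end{equation}
wherever these functions are defined.

Choose $r>0$ and $T\in(2,3)$ so that the cylinder $\{|x'|=r\}$ and the hyperplane $\{x_n=T\}$ do not meet $S$. By the minimum principle there is $c_1>0$ such that, for large $k$,
$$
w_k\ge c_1\qquad\hbox{on }\{|x'|\le r,\ 1/2\le x_n\le T\}.
$$
Fix $\vartheta\in(0,1/2)$ such that $w\le c_1/2$ on $\{|x'|\le r,\ x_n=\vartheta\}$, and consider the caps
$$
\Sigma_t=\{|x'|<r,\ \vartheta<x_n<t\},\qquad\vartheta<t\le1 .
$$
We claim that, for large $k$ and all such $t$, $w_k^t>w_k$ on $\partial\Sigma_t\cap\{x_n<t\}$. On the lateral boundary, the quotient $(w^t-w)/(t-x_n)$ extends to a continuous positive function on the compact set $\{|x'|=r,\ \vartheta\le x_n\le t\le1\}$, by \eqref{strict}. The claim there follows from the $C^1$ convergence. On the bottom, if $2t-\vartheta\le1/2$, we use that $\partial_nw_k>0$ on $\{|x'|\le r,\ \vartheta\le x_n\le1/2\}$. If $2t-\vartheta>1/2$, we use $w_k^t\ge c_1>w_k$.

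Now fix such a $k$. The function $w_k^t-w_k$ solves a linear equation with bounded coefficients in $\Sigma_t$, so the method of moving planes applies in the form given in \cite{BeN}. Namely, $w_k^t\ge w_k$ in $\Sigma_t$ for $t$ close to $\vartheta$, by the maximum principle in domains of small measure. The set of such $t$ is closed in $(\vartheta,1]$, and it is open by the same principle together with the strong maximum principle. At $t=1$ we obtain $w_k^1>w_k$ in $\Sigma_1$, and $\partial_nw_k(e_n)>0$ by Hopf's lemma. Finally, for $0\le s\le\vartheta$,
$$
w_k((2-s)e_n)\ge c_1>w_k(\vartheta e_n)\ge w_k(se_n).
$$
Hence $t=1$ is good at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conc}]
We claim that there is $\delta>0$ such that every $t\le\delta$ is good at every boundary point, for all positive solutions and all $g\in\G$. Otherwise there are solutions $u_k$ for which the smallest $t_k$ that is not good at some point $\xi_k$ tends to zero. After a rigid motion, $\xi_k=0$ and $\nu(0)=e_n$. The function $t_k^\alpha u_k(t_kx)$ solves \eqref{E} with the lower order term $t_k^{\alpha p}g_k(t_k^{-\alpha}\,\cdot)$. This term belongs to $\G$ for large $k$, and its value at $1$ is at most $2Kt_k^{\alpha(p-q)}\to0$. For the rescaled functions every $t<1$ is good at every boundary point, while $t=1$ is not good at $0$. This contradicts Lemma \ref{bdry}, and the first assertion follows.

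If $\max u_k\to\infty$, the maximum points stay at distance at least $\delta$ from $\partial\Omega$. So the blow--up set $S$ of a subsequence is not empty. It is discrete by Theorem \ref{interior}. It contains no point at distance less than $\delta$ from $\partial\Omega$, since it would then contain a segment. Hence it is finite. The convergence to zero in $\Omega\setminus S$ extends to the boundary by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
Suppose $u\not\equiv0$, so that $u>0$. For $\xi\in\partial\R^n_+$ let $h(\xi)\in(0,\infty]$ be the smallest $t$ that is not good at $\xi$. The function $h$ is lower semicontinuous. If it is finite somewhere, let $\xi_k$ minimize $h(\xi)+|\xi|/k$, and put $t_k=h(\xi_k)$. Then $h(\xi)\ge t_k-|\xi-\xi_k|/k$ for all $\xi$. So the functions $t_k^\alpha u(\xi_k+t_kx)$ satisfy the assumptions of Lemma \ref{bdry} with $g_k=0$, but not its conclusion.

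Therefore $h\equiv\infty$, and $u$ is increasing in $x_n$. But then the solutions $k^\alpha u(kx)$ tend to infinity at every point of the positive $x_n$--axis. This contradicts Theorem \ref{interior}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Fix $a_1>\lambda_1$. After enlarging $K$, the functions $g_a(t)=g(t)+at$, $0\le a\le a_1$, belong to $\G$, and $\I_{g_a}\ge\I_g$. An unbounded sequence of positive solutions of the corresponding problems would have a nonempty blow--up set in $\Omega$, by Theorem \ref{conc}. By Theorem \ref{interior}, this contradicts $\I_g(m)\to\infty$. So all these solutions satisfy $\|u\|_\infty<R$ for some $R$.

Let $\mathcal C$ be the cone of nonnegative functions in $C(\overline\Omega)$, and let $\mathcal C_r=\{v\in\mathcal C:\|v\|_\infty<r\}$. For $v\in\mathcal C$ and $s\ge0$, let $\mathcal T_{a,s}v$ be the solution of
$$
-F(D^2u)=f(v)+av+s\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\partial\Omega .
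$$
This defines a completely continuous family of maps of $\mathcal C$ into itself, whose nonzero fixed points are positive in $\Omega$. By the bound just proved, the fixed point index of $\mathcal T_{a,0}$ in $\mathcal C_R$ does not depend on $a\in[0,a_1]$. By the definition of $\lambda_1$, the map $\mathcal T_{a_1,s}$ has no nonzero fixed point for $s\ge0$. Hence it has no fixed point at all for $s>0$, and the index is $0$.

Assume now $g'(0)<\lambda_1$. Choose $a<\lambda_1$ and $r\in(0,R)$ with $f(t)\le at$ on $[0,r]$. We recall that for $a<\lambda_1$ every function with $F(D^2u)+au\ge0$ in $\Omega$ and $u\le0$ on $\partial\Omega$ is nonpositive (see \cite{Ar}). So $u=\tau\mathcal T_{0,0}u$ has no solution with $\|u\|_\infty=r$ for $\tau\in[0,1]$, and the index of $\mathcal T_{0,0}$ in $\mathcal C_r$ is $1$. Its index in $\mathcal C_R\setminus\overline{\mathcal C_r}$ is therefore $-1$, and a positive solution exists.

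(ii) If $\I_g$ is bounded, Lemma \ref{ode}(a) and \eqref{J} give
\begin{equation}\label{pos}
V_m(r)\ge m^{-\sigma}\big(c\,(1/m+r)^{-\gamma}-C\big)\qquad\hbox{for }r\le\theta,\ m\ge m_0 .
\end{equation}
So there are $r_*>0$ and $m_2$ such that $V_m>0$ on $[0,r_*]$ for $m\ge m_2$. For $0<m\le m_2$ we have $f(V_m)\le Cm^\alpha$. Then \eqref{rad} gives $V_m(r)\ge m^\alpha(1-Cr^2)$, and the same conclusion holds after decreasing $r_*$. Positive solutions in a ball are radial by \cite{DS}, so there are none in balls of radius at most $r_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BN}]
For $g(t)=t^s$ with $1\le s<p$ we have
\begin{equation}\label{power}
\I_g(m)=m^{\gamma-\alpha(p-s)}\int_0^m(1+r)^{-\gamma s}\,r\,dr .
\end{equation}
If $s=1$, then $\alpha(p-s)=2$. So $\I_g(m)\to\infty$ when $\gamma\ge2$, and $\I_g$ is bounded when $\gamma<2$. We conclude by Theorem \ref{main}, since by scaling the problem with coefficient $a$ in a ball of radius $R$ is equivalent to the problem with coefficient $1$ in a ball of radius $R\sqrt a$.
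\end{proof}

\begin{remark}
If $s>1$, then \eqref{power} tends to infinity when $\gamma>\alpha(p-s)$. Otherwise it is bounded: this is clear if $\gamma s>2$, and if $\gamma s\le2$ it is $O(m^{-\sigma(s-1)}\log m)$. This proves the statement on $g(u)=bu^q$ made in the Introduction.
\end{remark}

\begin{remark}
The condition $\I_g(m)\to\infty$ is necessary and sufficient for the positive solutions of \eqref{E} in any open set to be locally uniformly bounded, with no boundary condition. It is sufficient by Theorem \ref{interior}. If $\I_g(m_k)$ is bounded for some $m_k\to\infty$, then \eqref{pos} holds for $m=m_k$, and the $V_{m_k}$ form an unbounded sequence of positive solutions in a fixed ball.
\end{remark}

\begin{remark}
The index found in the proof of Theorem \ref{main} is stable under small perturbations of the map. So, under the assumptions of Theorem \ref{main}(i) and if $g'(0)<\lambda_1$, the Dirichlet problem for $\M(D^2u)+u^s+g(u)=0$ has a positive solution for all $s$ close to $p$, including supercritical values. We do not determine the exact set of coefficients $a$ for which Theorem \ref{BN} holds when $\tilde n<4$, nor the domains in which \eqref{D} is solvable with $g=0$.
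\end{remark}

\end{document}
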